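\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ri}{\mathcal{R}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{other}{Theorem}
\renewcommand{\theother}{\Alph{other}}

\begin{document}

\title{The Painlev\'e problem for the minimal surface equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact set $E\subset\R^d$, $d\geq2$, is removable for Lipschitz solutions of the minimal surface equation if and only if it supports no non-zero measure with growth of degree $d-1$ and finite Jones--Wolff energy. The removable sets are therefore the same as for Lipschitz harmonic functions, and in the plane they are the sets of zero analytic capacity. We also show that the largest flux through $E$ of a minimal graph with a given bound on the slope is comparable to the Lipschitz harmonic capacity of $E$.
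\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq2$ and put $n=d-1$. The mean curvature of a locally Lipschitz function $u$ on an open subset of $\R^d$ is the distribution
\[
\M u=\dv A(\nabla u),\qquad A(q)=\frac{q}{\sqrt{1+|q|^2}}.
\]
We call $u$ \emph{minimal} in an open set if $\M u=0$ there, in which case $u$ is real analytic there. A compact set $E\subset\R^d$ is \emph{removable for Lipschitz minimal graphs} if, for every open set $U$, each locally Lipschitz function on $U$ that is minimal in $U\setminus E$ is minimal in $U$. The purpose of this paper is to describe these sets geometrically.

The same question for the Laplacian is known as the Painlev\'e problem for Lipschitz harmonic functions. There the removable sets are the null sets of the capacity
\[
\kappa(E)=\sup\{|\langle\Delta u,1\rangle|\colon u \text{ is $1$-Lipschitz in $\R^d$ and harmonic in }\R^d\setminus E\}.
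\]
Its geometric description requires some notation. A positive measure $\mu$ in $\R^m$, $m>n$, has \emph{growth $c_0$} if $\mu(B(x,r))\leq c_0r^n$ for all $x$ and $r$. We write
\[
\theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad
\beta_\mu(x,r)^2=\inf_P\frac1{r^n}\int_{B(x,r)}\Big(\frac{\dist(y,P)}{r}\Big)^2d\mu(y),
\]
where $P$ runs over the $n$-planes. The \emph{Jones--Wolff energy} of $\mu$ is
\[
\E(\mu)=\iint_0^\infty\beta_\mu(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x).
\]
For a compact set $E\subset\R^d$ we define
\[
\Ca(E)=\sup\{\|\mu\|\colon \supp\mu\subset E,\ \mu\text{ has growth }1,\ \E(\mu)\leq\|\mu\|\}.
\]

Girela-Sarri\'on \cite[Main Lemma]{G}, extending a planar theorem of Azzam and Tolsa \cite{AT}, showed that $\E$ controls all odd singular integrals with $C^2$ kernels, in any codimension. We need his result only for the truncated Riesz transforms
\[
T_t\mu(x)=\int_{|x-y|>t}\frac{x-y}{|x-y|^{n+1}}\,d\mu(y).
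\]

\begin{other}\label{thA}
Let $\mu$ be a compactly supported measure in $\R^m$ with growth $c_0$. Then, for all $t>0$,
\[
\|T_t\mu\|_{L^2(\mu)}^2\leq C(m,n,c_0)\,\big(\|\mu\|+\E(\mu)\big).
\]
\end{other}

He deduced a geometric lower bound for $\kappa$ and asked whether it can be reversed. D\k{a}browski and Tolsa \cite{DT}, building on \cite{To,V,NToV}, proved that it can.

\begin{other}\label{thB}
For every compact set $E\subset\R^d$, $\kappa(E)\approx\Ca(E)$.
\end{other}

Much less is known for nonlinear equations. Bers \cite{B} proved that isolated singularities of minimal graphs in the plane are removable. Nitsche \cite{N} for $d=2$, and De Giorgi and Stampacchia \cite{DS} for all $d$, extended this to compact sets with $\HH^n(E)=0$; these results need no bound on the gradient. Removable sets have been characterized by Hausdorff measures for $C^{1,\alpha}$ minimal graphs \cite{P} and for H\"older continuous $p$-harmonic functions \cite{KZ}. The Lipschitz class lies between these two scales, and already for the Laplacian no Hausdorff measure decides the question there. We know of no earlier solution of the Lipschitz problem for a nonlinear elliptic equation. Our main result is the following.

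\begin{theorem}\label{th1}
For a compact set $E\subset\R^d$, $d\geq2$, the following are equivalent.
\begin{enumerate}
\item[(a)] $E$ is removable for Lipschitz minimal graphs.
\item[(b)] $E$ supports no non-zero measure $\mu$ with growth $1$ and $\E(\mu)<\infty$.
\item[(c)] $E$ is removable for Lipschitz harmonic functions.
\end{enumerate}
\end{theorem}

There is also a quantitative statement. For $L>0$, consider the nonlinear capacity
\[
\kappa_L(E)=\sup\{|\langle\M u,1\rangle|\colon u\text{ is $L$-Lipschitz in $\R^d$ and minimal in }\R^d\setminus E\}.
\]
The number $\langle\M u,1\rangle$ is the flux of $A(\nabla u)$ through any sphere enclosing $E$.

\begin{theorem}\label{th2}
For every compact set $E\subset\R^d$ and every $L>0$,
\[
c(d)\min(L,1)\,\Ca(E)\leq\kappa_L(E)\leq C(d,L)\,\Ca(E).
\]
In particular, $\kappa_L$ is comparable to $\kappa$.
\end{theorem}

The main theorems of the linear theory now carry over to minimal graphs.

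\begin{corollary}\label{cor}
Let $E\subset\R^d$ be compact.
\begin{enumerate}
\item If $\HH^n(E)<\infty$, then $E$ is removable for Lipschitz minimal graphs if and only if it is purely $n$-unrectifiable.
\item Removability for Lipschitz minimal graphs is invariant under bi-Lipschitz maps of $\R^d$.
\item If $d=2$, then $E$ is removable for Lipschitz minimal graphs if and only if it has zero analytic capacity.
\end{enumerate}
\end{corollary}

These results do not follow from the linear ones by perturbation. The slope is not assumed to be small, and the coefficients of the linearized equation are merely bounded near $E$. Our proof does not use the methods of \cite{DT}, and Theorem \ref{thB} serves only to pass from $\Ca$ to $\kappa$.

The idea is as follows. The monotonicity formula expresses the failure of a graph to be a cone as a Riesz transform of its mean curvature. This Riesz transform has dimension $n$ and acts in $\R^{n+2}$, so it is important that Theorem \ref{thA} holds in higher codimension. That theorem bounds it by the \emph{square root} of the energy. In turn, the energy is bounded by the failure to be a cone, by an argument modelled on the best-plane estimate of Naber and Valtorta \cite{NV}. Together these inequalities bound the energy, with no smallness assumption. For the converse we solve the equation with a prescribed mean curvature that is switched off where the slope is large. A weighted form of the same formula shows that little mass is lost. Since the monotonicity formula is special to the area functional, we obtain nothing for other equations, such as the $p$-Laplacian.

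Section 2 collects some preliminary facts. Sections 3 and 4 contain the monotonicity identity and its relation to the $\beta$-numbers, which are combined in Section 5. In Section 6 we extract a measure of finite energy from a singular minimal graph, and in Section 7 we construct a graph from such a measure. The theorems are proved in Section 8 and the corollary in Section 9.

\section{Preliminaries}

\subsection{Notation}
Balls are open, and $\lambda B$ is the concentric dilate of $B$. We identify an absolutely continuous measure with its density. We put $c_d=\HH^{d-1}(\mathbb S^{d-1})$, $p=2d$ and $p'=p/(p-1)$. Notice that $p'<d/(d-1)<p$. The parameters on which the constants in $\lesssim$ may depend are indicated in each section.

If $\omega\leq\mu$, then $\beta_\omega\leq\beta_\mu$ and $\theta_\omega\leq\theta_\mu$. Also $\beta_\mu^2\leq\theta_\mu$ and $\E(\lambda\mu)=\lambda^3\E(\mu)$. Hence condition (b) of Theorem \ref{th1} means that $\Ca(E)=0$.

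We use freely the comparison principle, the strong maximum principle and the regularity theory for quasilinear elliptic equations; see \cite{GT}.

\subsection{The $T(1)$ theorem}
We need the non-homogeneous $T(1)$ theorem in the following form; see \cite{NTV} and \cite[Chapters 2 and 9]{Tb}.

\begin{other}\label{thC}
Let $\mu$ be a compactly supported measure in $\R^m$ with growth $1$, and let $\lambda,H\geq1$. Suppose that
\[
\int_Q|T_t(\chi_Q\mu)|^2\,d\mu\leq H\mu(\lambda Q)
\]
for all cubes $Q$ and all $t>0$. Then the operator $f\mapsto\sup_t|T_t(f\mu)|$ is bounded in $L^2(\mu)$, with norm at most $C(m,n,\lambda)H^{1/2}$.
\end{other}

\subsection{Limits of graphs}

\begin{lemma}\label{limit}
Let $v_j$ be uniformly Lipschitz functions in an open set $U$ that converge locally uniformly to $v$. Suppose that the $\sigma_j=\M v_j$ are positive measures supported in a fixed compact subset of $U$. Then $\sigma_j$ converges weakly to $\sigma=\M v$, and $\E(\sigma)\leq\liminf\E(\sigma_j)$.
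\end{lemma}

\begin{proof}
The masses $\|\sigma_j\|$ are bounded because $|A|\leq1$. Since $A$ is strongly monotone on bounded sets, for $0\leq\chi\in C_c^\infty(U)$ we have
\[
\int\chi|\nabla(v_i-v_j)|^2\leq C\int\chi\,\big(A(\nabla v_i)-A(\nabla v_j)\big)\cdot\nabla(v_i-v_j)\leq C'\sup_{\supp\chi}|v_i-v_j|.
\]
Thus $\nabla v_j\to\nabla v$ in $L^2_{loc}$, which gives the first claim.

If $x_j\to x$, then $\liminf\theta_{\sigma_j}(x_j,r)\geq\theta_\sigma(x,r)$. The same inequality holds for $\beta$, as one sees by taking a convergent subsequence of almost optimal planes. The second claim follows from Fatou's lemma for weakly convergent measures.
\end{proof}

\section{The monotonicity identity}

Let $v\in W^{2,p}_{loc}(U)$ be $L$-Lipschitz in a convex open set $U$, and suppose that $\sigma=\M v$ has a locally bounded density. Let $\Sigma\subset\R^{d+1}$ be the graph of $v$. Capital letters denote lifted points, so that $X=(x,v(x))$ and $Y=(y,v(y))$. The lift to $\Sigma$ of a measure $\omega$ is denoted by $\tilde\omega$. Set
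\[
\xi=(-\nabla v,1),\qquad W=|\xi|,\qquad a=W\,I-\frac{\nabla v\otimes\nabla v}{W}.
\]
Then $\dv(a\nabla\,\cdot\,)$ is $W$ times the Laplace--Beltrami operator of $\Sigma$, and $a\nabla v=A(\nabla v)$.

Let $K(Z)=Z/|Z|^d$ be the $n$-dimensional Riesz kernel in $\R^{d+1}$. Write $K=\nabla G$ with $G$ radial, and put $G_y(x)=G(X-Y)$. We define
\[
\Ri(f\omega)(y)=\int K(Y-X)\,f(x)\,d\omega(x),
\]
where the product is the scalar product if $f$ takes values in $\R^{d+1}$. This notation is used only for bounded $f$ and for $\omega$ with bounded density and with $f\omega$ compactly supported, so the integral converges absolutely. Finally, let
\begin{equation}\label{kdef}
h(x,y)=\xi(x)\cdot(X-Y)=v(x)-v(y)-\nabla v(x)\cdot(x-y),\qquad
k(x,y)=\frac{d\,h(x,y)^2}{W(x)\,|X-Y|^{d+2}}.
\end{equation}
The function $h(\cdot,y)$ vanishes identically precisely when $\Sigma$ is conical about $Y$. Since $v\in C^{1,1/2}_{loc}$, the function $k(\cdot,y)$ is locally integrable.

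The next lemma is the classical monotonicity identity \cite[\S17]{S} with a weight.

\begin{lemma}\label{mono}
For every compactly supported $\varphi\in W^{1,p}(U)$ and every $y\in U$,
\begin{equation}\label{I}
c_d\,\varphi(y)+\int\varphi(x)k(x,y)\,dx=\Ri(\varphi\xi\sigma)(y)-\int a\nabla\varphi\cdot\nabla G_y\,dx.
\end{equation}
Consequently,
\begin{equation}\label{II}
\Big|\int\varphi(x)k(x,y)\,dx-\Ri(\varphi\xi\sigma)(y)\Big|\leq C(d,L)\int\frac{|\nabla\varphi(x)|}{|x-y|^{d-1}}\,dx,
\end{equation}
where $C(d,L)\leq C(d)L^2$ if $L\leq1$.
\end{lemma}

\begin{proof}
For compactly supported fields $V$, the first variation formula reads
\[
\int_\Sigma\dv_\Sigma V\,d\HH^d=-\int\xi\cdot V\,d\sigma.
\]
Apply it to $V=\varphi(x)\,\zeta(|X-Y|/\rho)\,K(X-Y)$, where $\zeta$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. We have $d\HH^d=W\,dx$ and, for $x\neq y$,
\[
W\,\nabla_\Sigma\varphi\cdot K(X-Y)=a\nabla\varphi\cdot\nabla G_y,\qquad W\dv_\Sigma K(X-Y)=k(x,y).
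\]
The term in which $\zeta$ is differentiated tends to $c_d\varphi(y)$ as $\rho\to0$. Indeed, $\Sigma$ is $C^1$, $\varphi$ is continuous, and for a $d$-plane through $Y$ and $\varphi=1$ this term equals $c_d$. The other terms converge by dominated convergence, because $\nabla G_y\in L^{p'}_{loc}$. As $K$ is odd, we obtain \eqref{I}.

To get \eqref{II}, use
\[
c_d\,\varphi(y)=-\int\nabla\varphi(x)\cdot\frac{x-y}{|x-y|^{d}}\,dx
\quad\text{and}\quad
\Big|a\nabla G_y(x)-\frac{x-y}{|x-y|^{d}}\Big|\leq \frac{C(d,L)}{|x-y|^{d-1}}.
\]
The second inequality follows from $\nabla G_y(x)=\big(x-y+(v(x)-v(y))\nabla v(x)\big)/|X-Y|^d$, which also shows that the constant is $O(L^2)$ for $L\leq1$.
\end{proof}

\section{The estimate of the $\beta$-numbers}

We keep the notation of Section 3. The constants in this section depend on $d$, $c_0$ and an upper bound for $L$.

\begin{lemma}\label{flat}
Let $\omega$ be a compactly supported measure in $U$ with growth $c_0$. Suppose that $\|\omega\|\leq c_0r_0^n$ and $\dist(\supp\omega,\partial U)>3r_0$, and put
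\[
J=\iint_{|x-y|<3r_0}k(x,y)\,dx\,d\omega(y).
\]
Then:
\begin{enumerate}
\item $\E(\tilde\omega)\lesssim\E(\omega)+J+\|\omega\|$.
\item If $\omega=\M v$, then $\E(\omega)\lesssim J+\|\omega\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For both $\omega$ and $\tilde\omega$ we have $\beta^2\theta\leq\|\omega\|^2r^{-2n}$. So the radii $r\geq r_0$ contribute at most $C\|\omega\|$ to either energy. For $r<r_0$ and $y,z\in\supp\omega$, set
\[
D(y,r)=\frac1{r^{d+2}}\int_{B(y,3r)}h(x,y)^2\,dx,\qquad
\Delta(z,r)=\frac1{\omega(B(z,r))}\int_{B(z,r)}D(y,r)\,d\omega(y).
\]
Covering $B(y,r)$ by balls of radius $r/2$ shows that $\int_{B(y,r)}\omega(B(z,r))^{-1}d\omega(z)\leq C(d)$. By Fubini's theorem,
\begin{equation}\label{Delta}
\iint_0^{r_0}\Delta(z,r)\,\frac{dr}r\,d\omega(z)\lesssim\iint_0^{r_0}D(y,r)\,\frac{dr}r\,d\omega(y)\lesssim J.
\end{equation}

Fix $B=B(z,r)$ and abbreviate $\theta=\theta_\omega(z,r)$, $\beta=\beta_\omega(z,r)$, $\Delta=\Delta(z,r)$. Let $q$ be the mean of $\nabla v$ on $2B$ and $\Gamma$ the mean of $(\nabla v-q)\otimes(\nabla v-q)$ on $2B$, both for Lebesgue measure. Choose $y'\in B\cap\supp\omega$ with $D(y',r)\leq\Delta$, and put $\ell(y)=v(y')+q\cdot(y-y')$. By \eqref{kdef},
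\[
h(x,y')-h(x,y)=v(y)-\ell(y)-(\nabla v(x)-q)\cdot(y-y').
\]
Square this identity, average over $x\in2B$, and integrate over $y\in B$. The cross term vanishes, and we get
\begin{equation}\label{split}
\int_B\Big(|v(y)-\ell(y)|^2+\Gamma(y-y')\cdot(y-y')\Big)d\omega(y)\lesssim r^2\,\omega(B)\,\Delta.
\end{equation}

(1) Let $P$ be an optimal hyperplane for $\beta$, and let $\tilde P$ be the graph of $\ell$ over $P$. Then $\dist(Y,\tilde P)\lesssim\dist(y,P)+|v(y)-\ell(y)|$. The ball $B(Z,r)$ projects into $B$, so \eqref{split} gives $\beta_{\tilde\omega}(Z,r)^2\lesssim\beta^2+\theta\Delta$. Also $\theta_{\tilde\omega}(Z,r)\leq\theta\leq c_0$. Hence $\beta_{\tilde\omega}^2\theta_{\tilde\omega}\lesssim\beta^2\theta+\Delta$, and \eqref{Delta} applies.

(2) Take a cutoff $\chi$ that equals $1$ on $B$ and is supported in $2B$. Since $A$ is $1$-Lipschitz,
\[
\omega(B)\leq-\int\big(A(\nabla v)-A(q)\big)\cdot\nabla\chi\,dx\lesssim r^n(\operatorname{tr}\Gamma)^{1/2}.
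\]
So the largest eigenvalue of $\Gamma$ is at least $c\,\theta^2$. If $e$ is a unit eigenvector for it, \eqref{split} yields
\[
\theta^2\beta^2r^{n+2}\leq\theta^2\int_B|e\cdot(y-y')|^2\,d\omega(y)\lesssim r^{n+2}\,\theta\,\Delta.
\]
Thus $\beta^2\theta\lesssim\Delta$, and \eqref{Delta} applies again.
\end{proof}

\section{The main lemma}

\begin{lemma}[Main Lemma]\label{main}
Let $v$ be $L$-Lipschitz and $C^2$ in a ball $B_0$ of radius $R$. Suppose that $\sigma=\M v$ is non-negative and supported at distance at least $\tau R$ from $\partial B_0$. Then $\sigma$ has growth $C$ and $\E(\sigma)\leq C\|\sigma\|$, where $C=C(d,L,\tau)$.
\end{lemma}

\begin{proof}
Put $r_0=\tau R/4$. Choose $\chi\geq0$ with compact support in $B_0$, equal to $1$ on the $3r_0$-neighbourhood of $\supp\sigma$, and with $|\nabla\chi|\lesssim1/r_0$. Test $\M v=\sigma$ against $\chi$, and against $\chi$ times a cutoff of a ball. Since $|A|\leq1$, we find that $\|\sigma\|\lesssim r_0^n$ and that $\sigma$ has growth $C$.

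Let $J$ be as in Lemma \ref{flat}, with $\omega=\sigma$. It is finite because $v$ is $C^2$. The two parts of that lemma give
\begin{equation}\label{EJ}
\E(\sigma)+\E(\tilde\sigma)\lesssim J+\|\sigma\|.
\end{equation}
Now integrate \eqref{II}, with $\varphi=\chi$, against $\sigma$. By the antisymmetry of $K$,
\[
J\leq C\|\sigma\|+\int\Ri(\xi\sigma)\,d\sigma=C\|\sigma\|-\int\xi\cdot\Ri\sigma\,d\sigma
\lesssim\|\sigma\|+\|\sigma\|^{1/2}\|\Ri\sigma\|_{L^2(\sigma)}.
\]
Theorem \ref{thA}, applied to $\tilde\sigma$ in $\R^{d+1}$, and \eqref{EJ} give $\|\Ri\sigma\|^2_{L^2(\sigma)}\lesssim\|\sigma\|+J$. Therefore
\[
J\lesssim\|\sigma\|+\|\sigma\|^{1/2}J^{1/2},
\]
so $J\lesssim\|\sigma\|$. The lemma follows from \eqref{EJ}.
\end{proof}

\section{From singular graphs to measures}

The mean curvature of a Lipschitz function that is minimal off $E$ need not be a measure. An obstacle problem replaces it by a positive measure on $E$. The slope stays bounded by the translation argument of Hilbert--Haar theory \cite[Chapter 1]{Gi}.

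\begin{lemma}\label{extract}
Let $E$ be compact and let $B_0$ be a ball of radius $R$. Let $u$ be Lipschitz in $\overline{B_0}$ and minimal in $B_0\setminus E$. Suppose that:
\begin{itemize}
\item $\phi\geq u$ is $L_0$-Lipschitz in $\overline{B_0}$, and $\phi=u$ on $E\cap\overline{B_0}$;
\item $\psi\in C^2(\overline{B_0})$ satisfies $|\nabla\psi|+R|D^2\psi|\leq L_0$, and on $\partial B_0$ we have $\psi\leq u$ and $\psi<\phi$.
\end{itemize}
Let $w$ be the minimal function in $B_0$ with boundary values $\psi$, and let $\tau>0$ be such that $\{w\geq\phi\}$ is at distance at least $\tau R$ from $\partial B_0$. Then there is a Lipschitz function $v\leq u$, with $v=\psi$ on $\partial B_0$, such that $\M v$ is a positive measure supported on $E\cap\{w\geq\phi\}$ and
\[
\|\M v\|\leq C(d,L_0,\tau)\,\Ca(E).
\]
\end{lemma}

\begin{proof}
The function $\psi$ satisfies the bounded slope condition with a constant $Q\leq C(d)L_0$. That is, for each $x_1\in\partial B_0$ there are affine functions $\ell^\pm$ of slope at most $Q$ with $\ell^-\leq\psi\leq\ell^+$ on $\partial B_0$ and equality at $x_1$. Put $L=2Q+L_0$.

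Let $F$ be a smooth, uniformly convex function with bounded Hessian such that $F(q)=\sqrt{1+|q|^2}$ for $|q|\leq L+1$. For $t\geq0$, let $v_t$ minimize $\int_{B_0}\big(F(\nabla v)+\frac t2(v-\phi)_+^2\big)$ among the $W^{1,2}$ functions with boundary values $\psi$. Then
\begin{equation}\label{pen}
\dv\big(DF(\nabla v_t)\big)=t\,(v_t-\phi)_+,
\end{equation}
and this equation obeys the comparison principle.

We claim that $v_t$ is $L$-Lipschitz. Fix $x_1\in\partial B_0$, and let $\delta(x)$ be the distance from $x$ to the tangent plane of $\partial B_0$ at $x_1$. On $B_0$ the function $\delta$ is affine and $\delta\geq\dist(\cdot,\partial B_0)$. Since $\ell^-\leq\phi$ on $\partial B_0$, it follows that $\ell^--(Q+L_0)\delta\leq\phi$ in $B_0$. So this affine function solves \eqref{pen}, while $\ell^+$ is a supersolution. By comparison,
\[
\ell^--(Q+L_0)\delta\leq v_t\leq\ell^+,\qquad\text{and hence}\qquad |v_t(x)-v_t(x_1)|\leq L|x-x_1|.
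\]
For $b\in\R^d$, the function $v_t(\cdot+b)-L|b|$ is a subsolution of \eqref{pen} in $B_0\cap(B_0-b)$, because $\phi$ is $L$-Lipschitz. By the last inequality it is at most $v_t$ on the boundary of that set, and so also inside. This proves the claim.

Thus $\sigma_t=\M v_t=t(v_t-\phi)_+$, and $v_t$ is $C^2$ in $B_0$. Moreover $v_t\leq v_0=w$, so $\sigma_t$ is supported in $\{w\geq\phi\}$. By the Main Lemma, $\sigma_t$ has growth $C$ and $\E(\sigma_t)\leq C\|\sigma_t\|$.

Let $t\to\infty$ along a sequence for which $v_t$ converges uniformly to some $v$. By Lemma \ref{limit}, $\sigma=\M v$ is a positive measure with growth $C$ and $\E(\sigma)\leq C\|\sigma\|$. Since $\|\sigma_t\|$ is bounded, $v\leq\phi$. Since $\sigma_t$ is supported in $\{v_t\geq\phi\}$, the measure $\sigma$ is supported in $\{v=\phi\}$.

Now $v\leq u$ on the boundary of $B_0\setminus E$, and $\M v\geq0=\M u$ in that open set. Hence $v\leq u\leq\phi$ in $B_0$. In $B_0\setminus E$, the function $u-v\geq0$ is a supersolution of a linear uniformly elliptic equation. So on each component either $v<u$ or $v\equiv u$, and in both cases $\sigma$ vanishes there. Therefore $\supp\sigma\subset E$, and $\sigma/C'$ is admissible for $\Ca(E)$ if $C'$ is large enough.
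\end{proof}

\section{From measures to singular graphs}

In this section all constants depend only on $d$ and on the number $C_1$ in the next statement, which will later be chosen in terms of $d$.

\begin{lemma}\label{construct}
Let $\nu\neq0$ be a compactly supported measure in $\R^d$ with bounded density and growth $1$. Suppose that
\begin{equation}\label{hered}
\E(\nu\lfloor_F)\leq C_1\nu(F)\quad\text{for every Borel set }F.
\end{equation}
There are constants $L_*,c_*\in(0,1)$ such that, if $0<L\leq L_*$ and $\epsilon=c_*L$, then there is an $L$-Lipschitz function $v$ on $\R^d$ with $0\leq\M v\leq\epsilon\nu$ and $\|\M v\|\geq\epsilon\|\nu\|/2$.
\end{lemma}

We first take any small $L$ and $\epsilon$, and fix their ratio at the end. Bounds that involve the supremum of the density of $\nu$ are used only to ensure that certain quantities are finite.

\subsection{The equation}
Let $\zeta\colon[0,\infty)\to[0,1]$ be smooth, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Put $\tilde A(q)=q+\zeta(|q|/L)(A(q)-q)$, so that $|D\tilde A-I|\lesssim L^2$. The operator $\Pi=\nabla\Delta^{-1}\dv$ is bounded in $L^p$ and in $L^{p'}$.

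Given a density $0\leq\varrho\leq\epsilon\nu$, the equation $\dv\tilde A(\nabla v)=\varrho$ can be written as
\[
\nabla v=\nabla\Delta^{-1}\varrho+\Pi\big(\nabla v-\tilde A(\nabla v)\big).
\]
For small $L$, the contraction principle gives a unique solution $\nabla v\in L^p(\R^d)$, which depends continuously on $\varrho\in L^p$. Comparing it with its translates gives $\|D^2v\|_p\lesssim\|\varrho\|_p$. Hence $\nabla v$ is H\"older continuous and tends to $0$ at infinity. The map $\varrho\mapsto\epsilon\,\zeta(4|\nabla v|/L)\,\nu$ is therefore continuous and compact in $L^p$. Schauder's theorem provides $v$ with
\begin{equation}\label{eqv}
\dv\tilde A(\nabla v)=\sigma:=\epsilon\,\zeta(4|\nabla v|/L)\,\nu.
\end{equation}

We claim that $|\nabla v|\leq L/2$. Otherwise $m=\max|\nabla v|>L/2$, and $m=\max\partial_ev$ for some unit vector $e$. Near each point where $\partial_ev=m$ we have $\sigma=0$, so $\partial_ev$ solves a linear elliptic equation there. By the strong maximum principle, $\{\partial_ev=m\}$ is open and closed. This contradicts the decay of $\nabla v$.

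So $\M v=\sigma$, and Sections 3 and 4 apply with $U=\R^d$. By Morrey's inequality, $|h(x,y)|$ is bounded by a multiple of
\[
\min\big(|x-y|^{3/2},\ |x-y|^{1/2}+|x-y|\,|\nabla v(x)|\big).
\]
Since $\nabla v\in L^p$, it follows that
\begin{equation}\label{finite}
\sup_y\int k(x,y)\,dx<\infty.
\end{equation}
In view of \eqref{eqv}, it remains to show that $|\nabla v|\leq L/4$ on half of the mass of $\nu$.

\subsection{$L^2$-boundedness of the Riesz transform on the graph}
For bounded $f$, let $\Ri_*(f\nu)(y)$ be the supremum over $t>0$ of the modulus of the integral defining $\Ri(f\nu)(y)$, restricted to $|X-Y|>t$.

\begin{lemma}\label{bounded}
$\|\Ri_*(f\nu)\|_{L^2(\nu)}\lesssim\|f\|_{L^2(\nu)}$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the best constant in this inequality. It is finite by Schur's test, because $\nu$ has bounded density and compact support.

Let $Q\subset\R^{d+1}$ be a cube that meets $\Sigma$, and let $F$ be the projection of $Q\cap\Sigma$. Then $F$ lies in a ball $B$ whose radius $r_0$ is comparable to the side of $Q$. The lift of $5B$ lies in $\lambda Q$, where $\lambda=\lambda(d)$. Take a cutoff $\chi$ that equals $1$ on $4B$ and is supported in $5B$. We apply, in this order, Theorem \ref{thA}, Lemma \ref{flat}(1) with \eqref{hered}, and \eqref{II}:
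\begin{align*}
\int_Q|T_t(\chi_Q\tilde\nu)|^2\,d\tilde\nu
&\lesssim\nu(F)+\int_F\int\chi(x)k(x,y)\,dx\,d\nu(y)\\
&\lesssim\nu(F)+\int_F|\Ri(\chi\xi\sigma)|\,d\nu\lesssim(1+\mathcal N)\,\nu(5B).
\end{align*}
The last step uses $0\leq\sigma\leq\nu$. Since $\nu(5B)\leq\tilde\nu(\lambda Q)$, Theorem \ref{thC} gives $\mathcal N^2\lesssim1+\mathcal N$.
\end{proof}

\subsection{An auxiliary norm and a Cotlar-type inequality}
The second term of \eqref{I} involves the values of $\varphi$ away from $\supp\nu$, so the norm of $L^2(\nu)$ is too weak to control it. Put $s=d-\frac12$, so that $n<s<d$, and define
\[
\nu^\sharp(x,r)=\sup_{\lambda\geq1}\lambda^{-s}\nu(B(x,\lambda r)).
\]
Then $\nu(B(x,r))\leq\nu^\sharp(x,r)\leq r^n$, and $\nu^\sharp(x,\lambda r)\leq\lambda^s\nu^\sharp(x,r)$ for $\lambda\geq1$. Let $\Mf$ be the family of positive measures $\omega$ with $\omega(B(x,r))\leq\nu^\sharp(x,r)$ for all $x$ and $r$, and set
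\[
\|\varphi\|_*=\sup_{\omega\in\Mf}\|\varphi\|_{L^2(\omega)}.
\]
We have $\nu\in\Mf$. Every $\omega\in\Mf$ has mass at most $\|\nu\|$, so bounded functions have finite norm. Since $s<d$, for $\omega\in\Mf$ and $B=B(x,r)$ we have
\begin{equation}\label{tail}
\sum_{j\geq0}2^{-jd}\,\omega(2^{j+1}B)\lesssim\nu^\sharp(x,r).
\end{equation}

Let $M$ be the centred Hardy--Littlewood maximal operator for Lebesgue measure. The first estimate below is a variant of a theorem of Adams \cite{A}.

\begin{lemma}\label{norm}
For bounded Borel functions $\varphi$ and $f$,
\[
\|M\varphi\|_*\lesssim\|\varphi\|_*\qquad\text{and}\qquad\|\Ri(f\nu)\|_*\lesssim\|f\|_{L^2(\nu)}.
\]
\end{lemma}

\begin{proof}
Fix $\omega\in\Mf$. Choose measurably balls $B_x$ centred at $x$ such that $M(\varphi^2)(x)$ is at most twice the mean of $\varphi^2$ on $B_x$. Let $\omega'$ have density $\int|B_x|^{-1}\chi_{B_x}\,d\omega(x)$. For every ball $B$ we have $\omega'(B)\leq\int M\chi_B\,d\omega$, so $c\,\omega'\in\Mf$ by \eqref{tail}. Thus
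\[
\int(M\varphi)^2\,d\omega\leq\int M(\varphi^2)\,d\omega\leq2\int\varphi^2\,d\omega'\lesssim\|\varphi\|_*^2.
\]

For the second estimate, put
\[
M^\sharp f(x)=\sup_{r>0}\frac1{\nu^\sharp(x,r)}\int_{B(x,r)}|f|\,d\nu.
\]
By the Vitali covering lemma, $M^\sharp$ maps $L^1(\nu)$ to $L^{1,\infty}(\omega)$. It is also bounded from $L^\infty(\nu)$ to $L^\infty(\omega)$, and hence from $L^2(\nu)$ to $L^2(\omega)$, uniformly in $\omega\in\Mf$. By Lemma \ref{bounded}, it suffices to prove that
\begin{equation}\label{cotlar}
|\Ri(f\nu)(x)|\lesssim M^\sharp\big(\Ri_*(f\nu)\big)(x)+M^\sharp f(x)\quad\text{for all }x\in\R^d.
\end{equation}

The supremum of $\nu(B(x,r))/r^s$ over $r>0$ is finite and positive. Choose $R$ at which at least half of it is attained, and put $B=B(x,R)$. Then $\nu^\sharp(x,r)\leq2(r/R)^s\nu(B)$ for all $r$. Since $s>n$ and $\nu(B)\leq R^n$, summing over dyadic annuli gives
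\[
\int_{2B}\frac{|f(y)|}{|x-y|^n}\,d\nu(y)\lesssim M^\sharp f(x).
\]
Now let $x'\in B$. For $y\notin2B$ we have $|K(X-Y)-K(X'-Y)|\lesssim R|x-y|^{-n-1}$. The set $\R^d\setminus2B$ contains $\{y\colon|X'-Y|>5R\}$, and their difference lies in $6B$, at distance at least $R$ from $x'$. Using $\nu^\sharp(x,r)\leq r^n$, we obtain
\[
|\Ri(f\chi_{\R^d\setminus2B}\,\nu)(x)|\leq\Ri_*(f\nu)(x')+CM^\sharp f(x).
\]
Average over $x'\in B$ with respect to $\nu$. Since $\nu^\sharp(x,R)\leq2\nu(B)$, this proves \eqref{cotlar}.
\end{proof}

\subsection{The estimate of the error term}
Put $S\varphi(y)=\int\varphi(x)k(x,y)\,dx$ and $\eta=L^2+\epsilon$.

\begin{lemma}\label{error}
If $\varphi\geq0$ is bounded and Borel, then $\|S\varphi\|_*\lesssim\eta\,\|\varphi\|_*$.
\end{lemma}

\begin{proof}
Fix $\omega\in\Mf$, and let $\omega_1$ be the measure with density $\int k(x,y)\,d\omega(y)$. We first show that
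\begin{equation}\label{carleson}
\omega_1(B)\lesssim\eta\,\nu^\sharp(z,r)\quad\text{for every ball }B=B(z,r).
\end{equation}
We have $k(x,y)\lesssim L^2|x-y|^{-d}$. So, by \eqref{tail}, the points $y\notin2B$ contribute at most $CL^2\nu^\sharp(z,r)$ to $\omega_1(B)$. For the other points, take a cutoff $\chi$ that equals $1$ on $B$ and is supported in $2B$. By \eqref{II}, Lemma \ref{norm} and $\sigma\leq\epsilon\nu$,
\[
\int_{2B}\int_Bk(x,y)\,dx\,d\omega(y)\lesssim L^2\omega(2B)+\int_{2B}|\Ri(\chi\xi\sigma)|\,d\omega
\lesssim L^2\omega(2B)+\epsilon\,\omega(2B)^{1/2}\nu(2B)^{1/2}.
\]
This proves \eqref{carleson}.

Next suppose that $|x'-y|\geq|x-y|=r$. Then $r+|x'-x|\leq3|x'-y|$, and
\[
|h(x',y)-h(x',x)|=|\xi(x')\cdot(X-Y)|\leq2Lr.
\]
Hence
\[
k(x',y)\lesssim k(x',x)+\frac{L^2r^2}{(r+|x'-x|)^{d+2}},
\]
and therefore
\[
\int_{|x'-y|\geq|x-y|}\varphi(x')k(x',y)\,dx'\lesssim S\varphi(x)+L^2M\varphi(x).
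\]
Write $(S\varphi(y))^2$ as a double integral in $x$ and $x'$. By symmetry, it is twice the integral over $|x'-y|\geq|x-y|$. Integrating in $y$ and using \eqref{carleson} and Lemma \ref{norm}, we get
\[
\int(S\varphi)^2\,d\omega\lesssim\int\varphi\,\big(S\varphi+L^2M\varphi\big)\,d\omega_1
\lesssim\eta\,\|\varphi\|_*\big(\|S\varphi\|_*+L^2\|\varphi\|_*\big).
\]
Take the supremum over $\omega$. Since $\|S\varphi\|_*<\infty$ by \eqref{finite}, and $L^2\leq\eta$, the lemma follows.
\end{proof}

\subsection{The proof of Lemma \ref{construct}}
We estimate $\nabla v$ by duality. The field $\nu\nabla v$ is bounded and has compact support, and $|a-I|\lesssim L^2$. So a Neumann series gives $\nabla\varphi\in L^p\cap L^{p'}$ with $\nabla\varphi=\Pi\big(\nu\nabla v+(I-a)\nabla\varphi\big)$. Equivalently,
\begin{equation}\label{dual}
\int a\nabla\varphi\cdot\nabla g\,dx=\int\nabla v\cdot\nabla g\,d\nu
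\end{equation}
whenever $\nabla g\in L^p$ or $\nabla g\in L^{p'}$. By the Sobolev inequalities, we may normalize $\varphi$ so that it is bounded, continuous and in $L^{p_1}$, where $1/p_1=1/p'-1/d$.

Apply \eqref{I} to $\varphi$ times a cutoff of $B(0,R)$, and let $R\to\infty$. The term in which the cutoff is differentiated is $O\big(R^{-d}\int_{B(0,2R)}|\varphi|\big)$, which tends to $0$. The other terms converge by \eqref{finite} and H\"older's inequality. So \eqref{I} holds for $\varphi$ itself.

A cutoff around $y$ splits $G_y$ into two functions with gradients in $L^{p'}$ and in $L^p$. Thus \eqref{dual} applies to $g=G_y$, and \eqref{I} becomes
\[
c_d\,\varphi=-S\varphi+\Ri(\varphi\xi\sigma)+\Ri(f\nu),\qquad f=(\nabla v,|\nabla v|^2).
\]
By Lemmas \ref{norm} and \ref{error},
\[
\|\varphi\|_*\lesssim\eta\,\|\varphi\|_*+\epsilon\,\|\varphi\|_{L^2(\nu)}+\|\nabla v\|_{L^2(\nu)}.
\]
We have $\|\varphi\|_{L^2(\nu)}\leq\|\varphi\|_*<\infty$. So, if $L$ and $\epsilon$ are small enough, $\|\varphi\|_{L^2(\nu)}\lesssim\|\nabla v\|_{L^2(\nu)}$.

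Finally take $g=v$ in \eqref{dual}, and recall that $a\nabla v=A(\nabla v)$. We obtain
\[
\int|\nabla v|^2\,d\nu=\int A(\nabla v)\cdot\nabla\varphi\,dx=-\int\varphi\,d\sigma
\lesssim\epsilon\,\|\nu\|^{1/2}\|\nabla v\|_{L^2(\nu)}.
\]
The integration by parts is legitimate because $A(\nabla v)\in L^p$, $\nabla\varphi\in L^{p'}$ and $\varphi\in L^{p_1}$. Hence $\int|\nabla v|^2\,d\nu\lesssim\epsilon^2\|\nu\|$. If $\epsilon=c_*L$ with $c_*$ small, Chebyshev's inequality gives $\nu(\{|\nabla v|>L/4\})\leq\|\nu\|/2$. By \eqref{eqv}, $\|\sigma\|\geq\epsilon\|\nu\|/2$. \qed

\section{The proofs of Theorems \ref{th1} and \ref{th2}}

\subsection{The lower bound in Theorem \ref{th2}}
Since $\kappa_L$ increases with $L$, we may assume that $L\leq L_*$. Let $\mu\neq0$ be admissible for $\Ca(E)$, and let $\mu_\delta$ be its convolution with $|B(0,\delta)|^{-1}\chi_{B(0,\delta)}$. Then $\mu_\delta$ has growth $1$, and its density is at most $C/\delta$. For $r\leq\delta$ we therefore have $\beta_{\mu_\delta}^2\theta_{\mu_\delta}\lesssim(r/\delta)^2$. For $r>\delta$ and $|b|<\delta$,
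\[
\beta_{\mu_\delta}(x+b,r)^2\,\theta_{\mu_\delta}(x+b,r)\lesssim\beta_\mu(x,3r)^2\,\theta_\mu(x,3r)+(\delta/r)^2.
\]
Hence $\E(\mu_\delta)\leq C(d)\|\mu\|$. Let $\nu$ be the restriction of $\mu_\delta$ to the set where
\[
\int_0^\infty\beta_{\mu_\delta}(x,r)^2\,\theta_{\mu_\delta}(x,r)\,\frac{dr}r\leq C_1:=2C(d).
\]
Then $\|\nu\|\geq\|\mu\|/2$, and $\nu$ satisfies \eqref{hered}.

Lemma \ref{construct} gives an $L$-Lipschitz function $v_\delta$, which we normalize by $v_\delta(0)=0$. Its mean curvature is a positive measure of mass at least $c_*L\|\mu\|/4$, supported within distance $\delta$ of $E$. Let $\delta\to0$ along a sequence for which $v_\delta$ converges locally uniformly to some $u$. By Lemma \ref{limit}, $u$ is minimal off $E$ and $\langle\M u,1\rangle\geq c_*L\|\mu\|/4$. \qed

\subsection{The upper bound in Theorem \ref{th2}}
Let $u$ be $L$-Lipschitz and minimal off $E$. Replacing $u$ by $-u$ if necessary, assume that $\langle\M u,1\rangle\geq0$. Take $B_0=B(0,R)$ with $E\subset\frac14B_0$.

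Interior estimates give $|D^2u|\leq C(d,L)/R$ outside $\frac12B_0$. So there is a function $\psi$ as in Lemma \ref{extract} with $\psi=u$ on $\partial B_0$ and $L_0\leq C(d,L)$. Let $\phi=u+9L(|x|-R/4)_+$. By the maximum principle, $w\leq u(0)+LR$. Hence $w<\phi$ outside $\frac12B_0$, and we may take $\tau=1/2$.

The function $v$ given by the lemma is minimal near $\partial B_0$ and $C^1$ up to $\partial B_0$. We have $v\leq u$, with equality on $\partial B_0$. So on $\partial B_0$ the tangential gradients of $u$ and $v$ agree, and $\partial_Nv\geq\partial_Nu$, where $N$ is the outer normal. By the monotonicity of $A$,
\[
\langle\M u,1\rangle=\int_{\partial B_0}A(\nabla u)\cdot N\,d\HH^n\leq\int_{\partial B_0}A(\nabla v)\cdot N\,d\HH^n=\|\M v\|\leq C(d,L)\,\Ca(E).
\]
The comparability with $\kappa$ follows from Theorem \ref{thB}. \qed

\subsection{The proof of Theorem \ref{th1}}
Conditions (b) and (c) are equivalent by Theorem \ref{thB}. If (b) fails, then $\Ca(E)>0$. Theorem \ref{th2} then gives a Lipschitz function on $\R^d$ that is minimal off $E$ and has non-zero flux, so (a) fails.

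Suppose now that (b) holds. Let $u$ be locally Lipschitz in $U$ and minimal in $U\setminus E$, and let $B_0$ be a ball with $\overline{B_0}\subset U$. Given $\delta>0$, choose a smooth $\psi$ with $\psi<u<\psi+\delta$ on $\partial B_0$. Let $w$ be the minimal function with boundary values $\psi$.

Apply Lemma \ref{extract} with $\phi=u$. Since $\Ca(E)=0$, the resulting function $v$ is minimal, so $w=v\leq u$. The same argument for $-u$ and $-\psi-\delta$ gives $u\leq w+\delta$. Thus $u$ is a uniform limit in $B_0$ of minimal functions. By the interior gradient estimate for the minimal surface equation \cite[Chapter 16]{GT}, the convergence is locally smooth. Hence $u$ is minimal in $B_0$, and (a) holds. \qed

\section{The proof of Corollary \ref{cor}}

By Theorem \ref{th1}, each statement is equivalent to the corresponding one for Lipschitz harmonic functions. For those, (1) is the theorem of David and Mattila \cite{DM} when $d=2$, and of Nazarov, Tolsa and Volberg \cite{NToV} in general. Statement (2) is the bi-Lipschitz invariance of $\kappa$ proved in \cite{DT}. Statement (3) holds because $\kappa$ is comparable to analytic capacity in the plane \cite{To}. \qed

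\end{document}
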